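\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\Qbar}{\overline{\mathbb Q}}
\newcommand{\Fbar}{\overline{\mathbb F}_p}
\newcommand{\Mbar}{\overline{\mathcal M}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Sp}{Sp}

\title[Andr\'e--Oort for Hodge generic subvarieties of strata]
{Andr\'e--Oort for Hodge generic subvarieties of moduli spaces of Abelian differentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

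\begin{document}
\maketitle

\begin{quote}
{\normalfont\fontsize{8}{10}\selectfont {\bfseries Abstract.} Klingler and Lerer conjectured that a subvariety of a stratum of Abelian differentials is bi-algebraic as soon as its arithmetic points (for instance, its square-tiled surfaces) are Zariski dense.

We prove this for all Hodge generic subvarieties, in every stratum and every dimension. The main step is a height bound for arithmetic points. It also shows that, in genus at least three and outside a proper subvariety, the Galois orbit of a square-tiled surface has size at least a fixed power of its number of squares. \par}
\end{quote}

\section{Introduction}

A variety containing too many special points should itself be special. For tori, Abelian varieties and Shimura varieties, this principle is the content of the Manin--Mumford and Andr\'e--Oort theorems, and it can be formulated on any space with a bi-algebraic structure.

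Klingler and Lerer \cite{KL} did so for moduli spaces of Abelian differentials. Let $g\geq2$, let $\kappa=(k_1,\dots,k_n)$ be a partition of $2g-2$, and let $\mathcal H(\kappa)$ be the projectivised stratum of pairs $(C,[\omega])$ whose zeroes have orders $k_1,\dots,k_n$. A point is \emph{arithmetic} if it is defined over $\Qbar$ and the ratios of its relative periods are algebraic. Its \emph{degree} is the dimension of the smallest quotient of the Jacobian from which $\omega$ is pulled back. Square-tiled surfaces are arithmetic points of degree one, and they are dense. A subvariety\footnote{Subvarieties of strata are closed, algebraic and irreducible.} is \emph{$\Qbar$-bi-algebraic} if it is defined over $\Qbar$ and is also given by algebraic equations over $\Qbar$ in period charts.

The \emph{Andr\'e--Oort conjecture for strata} \cite[Conj.~2.13]{KL} predicts that a subvariety with Zariski dense arithmetic points is $\Qbar$-bi-algebraic. It came with three companions. The Ax--Lindemann conjecture was proved by Bakker and Tsimerman \cite{BT}. The linearity of bi-algebraic subvarieties was disproved by Deroin and Matheus \cite{DM}, using factors of the cohomology with finite monodromy. The third asks for finiteness of the arithmetic points of degree at least three \cite[Conj.~2.14]{KL}.

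Call a subvariety \emph{Hodge generic} if one of its Jacobians has Mumford--Tate group $\mathrm{GSp}_{2g}$. Every subvariety through a very general point of a stratum is Hodge generic. For these subvarieties, we prove the Andr\'e--Oort conjecture together with the expected linearity.

\begin{theorem}\label{t.AO}
Let $S\subset\mathcal H(\kappa)$ be a Hodge generic subvariety whose arithmetic points are Zariski dense. Then $S$ is defined over $\Qbar$ and given by rational linear equations in period charts. More precisely, $S$ is a connected component of $\mathcal H(\kappa)$ or a hyperelliptic locus in such a component.
\end{theorem}

The proof depends on the Galois theory of arithmetic points. Let $D(x)$ be the degree of the field of moduli of $x\in\mathcal H(\kappa)(\Qbar)$. Let $h(x)\geq1$ be the Weil height of the curve marked by the zeroes, for a fixed ample class on $\Mbar_{g,n}$.

\begin{theorem}\label{t.Galois}
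Let $g\geq3$. There are a constant $c$ and finitely many subvarieties of $\mathcal H(\kappa)$, none of them Hodge generic, such that every arithmetic point $x$ outside them has degree one and satisfies
\[ h(x)\leq c\,D(x)\log(2D(x)). \]
If moreover $x$ is square-tiled, and $N$ is the least number of squares needed to tile it, then $N\leq(2D(x))^c$.
\end{theorem}

In particular, for $g\geq3$, the square-tiled surfaces defined over number fields of bounded degree are not Zariski dense in any component of a stratum. Neither are the arithmetic points of degree at least two, which is a weak form of \cite[Conj.~2.14]{KL}.

\begin{remark}
We do not treat subvarieties which are not Hodge generic, and linearity can fail for them. Indeed, by \cite[Thm.~2.2]{KL}, all algebraic points of the non-linear curve in $\mathcal H(12)$ constructed in \cite{DM} are arithmetic.
\end{remark}

We follow the strategy of Pila and Zannier \cite{PZ}, in which the difficulty is to bound Galois orbits from below. Only a factor of the Jacobian has complex multiplication (CM), so the bounds for CM points \cite{Ts} do not suffice. Isogeny estimates would suffice if the height of a square-tiled surface were smaller than every power of $N$, but the general bounds for Belyi covers \cite{Ja} are polynomial. The analogous problem for curves in $\mathcal A_2$ was solved by Daw and Orr \cite{DO} under a degeneration hypothesis, and in general in the recent preprint \cite{OA}. The latter uses that toric degenerations contribute little to the height of an Abelian surface with a CM factor of large degree.

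Our height bound has two ingredients. First, a curve with a CM factor gets almost none of its height from degenerations into certain loci, which we call negligible. This comes from a volume estimate, in the spirit of \cite{Ha} and \cite{DGH}. If the factor has dimension at least two, the whole boundary of $\Mbar_g$ is negligible. For torus covers it is not. The second ingredient says that their degenerations at large primes nevertheless fall into a negligible locus, with bounded ramification.

Section \ref{s.prelim} collects known results. The first ingredient is in Section \ref{s.negligible} and the second in Sections \ref{s.log} and \ref{s.reduction}. We bound heights in Section \ref{s.height}, count Galois conjugates in Section \ref{s.count}, and prove both theorems in Section \ref{s.proofs}.

\section{CM factors and monodromy}\label{s.prelim}

We label the zeroes $Z=\{P_1,\dots,P_n\}$ and regard $\mathcal H(\kappa)$ as a locally closed substack of $\mathcal M_{g,n}$. Stacks are tacitly replaced by varieties mapping finitely onto them when we speak of heights, volumes or monodromy. This changes $D(x)$ by a bounded factor. A sequence of points is \emph{generic} in a variety if each proper subvariety contains finitely many of its terms. Implied constants never depend on the term of the sequence under consideration.

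Let $x=(C,[\omega])$ be an arithmetic point and let $J$ be its Jacobian. Put
\[ D=D(x),\qquad M=2D(x)h(x). \]
There is a number field $K$ of degree $O(D)$ over which $C$, the $P_i$ and $\End J$ are defined, and over which $(C,Z)$ has stable reduction. By \cite[Thm.~2.2]{KL}, $\omega$ comes from a CM quotient of $J$ in which all the $P_i-P_j$ are torsion. This is the only property of $x$ that we use.

\begin{proposition}\label{p.factor}
There are $\theta,\theta'\in\End J$, of Rosati norm at most $M^{O(1)}$, such that:
\begin{enumerate}
\item $\theta$ is symmetric, $B=\theta(J)$ is a CM Abelian variety, $\omega\in\theta^*H^{1,0}(J)$, and $\theta(P_i-P_j)=0$ for all $i,j$;
\item $\theta'$ generates the centre of $\End J\otimes\Q$.
\end{enumerate}
Moreover, $B$ has degree at most $M^{O(1)}$ and stable Faltings height $h_F(B)\ll M^{1/4}$.
\end{proposition}

\begin{proof}
Since $h_F(J)\ll h(x)$, the following are at most $M^{O(1)}$: the discriminant of $\End J$ \cite{MW}, the order of $J(K)_{\rm tors}$ \cite{GR}, and the inverse of the least positive N\'eron--Tate height on $J(K)$ \cite{BG}. The Rosati form is integral and positive definite, so $\End J$ has a basis of norm at most $M^{O(1)}$. Linear algebra gives $\theta'$. It also gives, with the same bound, a non-zero integral multiple $\iota$ of the central projector onto the non-CM part of $J$ (we put $\iota=0$ if this part is trivial).

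Consider the lattice of $\phi\in\End J$ with $\phi\iota=0$ and $\phi(P_i-P_1)=0$ for all $i$. The points $P_i-P_1$ have N\'eron--Tate height $O(h(x))$. By Masser \cite{Ma}, the relations among a bounded number of points have generators of size polynomial in the heights of the points and in the last two quantities above. Hence our lattice has a basis $(\phi_j)$ of norm at most $M^{O(1)}$. Take $\theta=\sum\phi_j^\dagger\phi_j$. Its connected kernel is that of $(\phi_j)_j$, on which $\omega$ vanishes. This proves (1).

The isogeny $\theta|_B$ kills $B\cap B^\perp$, which bounds the degree of $B$. The discriminant of $\Z[\theta']$ is at most $M^{O(1)}$. So an isogeny of degree at most $M^{O(1)}$ links $B$ to a product of simple Abelian varieties with CM by maximal orders, of discriminants $|\Delta|\leq M^{O(1)}$. These have Faltings height $O_\eps(|\Delta|^\eps)$ for every $\eps>0$ \cite[Cor.~3.3]{Ts}. An isogeny changes the height by at most half the logarithm of its degree.
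\end{proof}

We fix these data and put $r=\dim B\geq1$. We shall also use the matrix lemma \cite{Au}: at every complex place, a Siegel-reduced period matrix of $J$ has entries of size at most $M^{O(1)}$, and the non-zero periods of $J$ have length at least $M^{-O(1)}$.

Next, consider a family of pointed curves $(C,Z)$ over a smooth irreducible variety $S$. Assume that its monodromy on $H=H^1(C,\Q)$ is Zariski dense in $\Sp(H)$. Let $G$ be the connected algebraic monodromy group of $V=H^1(C,Z;\Q)$. The \emph{period torsor} $\Omega\to S$ consists of the parallel transports $V_{s,\C}\to V_{s_0,\C}$, composed with the elements of the Zariski closure of the monodromy. It is algebraic and has an algebraic flat connection \cite{BT}. We say that $s\in S$ is \emph{very general} if $V_s$ has the generic Mumford--Tate group. This excludes countably many proper subvarieties.

\begin{lemma}\label{l.AS}
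\begin{enumerate}
\item $G$ is an extension of $\Sp(H)$ by $\Hom(H,V_0)$, for a subspace $V_0\subset\ker(V\to H)$. If $m=\dim V_0$, the space $F^1\subset V_\C$ of holomorphic forms lies in a flat rational subspace of dimension $2g+m$.
\item Let $X\subset\Omega$ be algebraic, and let $U$ be a component of its intersection with a leaf. If $\dim U>\dim S-\operatorname{codim}X$ and $U$ passes over a very general point, then the curve $C$ is constant along $U$.
\end{enumerate}
\end{lemma}

\begin{proof}
The kernel of $G\to\Sp(H)$ is a subrepresentation of $\Hom(H,\ker(V\to H))$, so it has the stated form. The $G$-coinvariants of $V$ are then $\ker(V\to H)/V_0$. By the theorem of the fixed part they form a quotient mixed Hodge structure of $V$, of type $(0,0)$. So $F^1$ maps to zero in it, which proves (1).

By the Ax--Schanuel theorem of \cite{BT}, the inequality in (2) implies that the Zariski closure of the projection of $U$ has connected monodromy group $G'\subsetneq G$. The connected monodromy group is normal in the generic Mumford--Tate group \cite{An}, so $G'$ is normal in $G$. A normal subgroup mapping onto $\Sp(H)$ contains $\Hom(H,V_0)$, as one sees by taking commutators. Hence $G'$ acts trivially on $H$. The Jacobian is therefore constant, and so is $C$ by Torelli's theorem.
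\end{proof}

The same normality shows that the assumption on monodromy holds for a Hodge generic subvariety containing an arithmetic point, because its Jacobian cannot be constant.

\section{Negligible degenerations}\label{s.negligible}

Let $\E$ be the Hodge bundle on $\Mbar_g$. Its dual has fibre $H^1(C,\mathcal O)=\Lie J$. Let $\Gr_r\to\Mbar_g$ be the bundle of $r$-planes $\Lambda\subset\E^\vee$, and put $Q=\det\Lambda^\vee$. Since $\E$ is nef, so is $Q$. Let
\[ \nu=rg-\tfrac{r(r-1)}2+r(g-r) \]
be the dimension of the variety of isotropic $r$-planes in $\C^{2g}$. We call a closed subset $W\subset\Gr_r$ lying over the boundary \emph{negligible} if $Q^\nu\cdot Y=0$ for every $\nu$-dimensional subvariety $Y\subset W$.

\begin{lemma}\label{l.negligible}
The following loci have negligible closure.
\begin{enumerate}
\item For any $r$, the locus where $C$ has a non-separating node.
\item For $r\geq2$, the locus where $C$ is singular.
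\item For $r=1$, the locus where $C$ is singular of compact type and $\Lambda$ restricts to zero on a component of positive genus.
\item For $r=1$, the locus where $C$ is of compact type and has a component in a given algebraic family of curves of genus $q$, with $0<q<g$, depending on fewer than $q$ moduli.
\end{enumerate}
\end{lemma}

\begin{proof}
On the normalisation of a boundary stratum, $\E^\vee$ is topologically a sum of dual Hodge bundles $\E_i^\vee$ of ranks $g_i$ and of a trivial bundle, after a finite cover. Mumford's relations $c(\E_i)c(\E_i^\vee)=1$ \cite{Mu} are the relations defining the cohomology of the Grassmannians of Lagrangians $F_i\subset\C^{2g_i}$. So it suffices to check that $Q^\nu=0$ in the model where $\E_i^\vee$ is replaced by the tautological bundle $F_i$, and the trivial bundle by a fixed Lagrangian in one more symplectic summand.

In the model, $Q$ is pulled back from the variety of isotropic $r$-planes in $\C^{2g}$. We need this map not to be onto. In cases (1) and (3), $\Lambda$ stays in a proper linear subspace. At a separating node, $\Lambda$ is isotropic for each of the two summands of the symplectic form, and this is a proper condition if $r\geq2$. This gives (2).

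For (4), take the top degree part of $c(\E)\,c(\E^\vee/\Lambda)=(1-Q)^{-1}$. We get $Q^{2g-1}=c_g(\E)\,c_{g-1}(\E^\vee/\Lambda)$. Now $c_g(\E)$ is a multiple of the top Chern class of the Hodge bundle of the given component. That class has degree $q$ and is pulled back from a variety of dimension less than $q$.
\end{proof}

We write $h_W$ for the height attached to the closed subscheme $W$. It is the weighted sum, over all places, of minus the logarithm of the distance to $W$. Let $h(C)\geq1$ be an ample height on $\Mbar_g$.

\begin{proposition}\label{p.proximity}
Let $T\subset\Gr_r$ be an irreducible subvariety over $\Qbar$ which does not lie over the boundary and has Zariski dense monodromy in $\Sp_{2g}$. Let $W$ be negligible and let $\eps>0$. Then the algebraic points $y=(C,\Lambda)$ of a dense open subset of $T$ satisfy
\[ h_W(y)\leq\eps\,h(C)+O_\eps(\max\{1,h_Q(y)\}). \]
\end{proposition}

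\begin{proof}
After blowing up, $T$ is smooth and the preimage of $W$ is a Cartier divisor, still denoted $W$. Choose $A$ with $A$ and $A+W$ very ample. Put $N=\dim T$ and $\rho=\min\{N,\nu\}$.

Over $\mathcal M_g$, represent $\Lambda$ by a space $\overline L$ of antiholomorphic forms. By Griffiths' curvature formulas, the curvature $\Theta$ of the Hodge metric on $Q$ is, up to a positive constant, the sum of two squared norms: that of the second fundamental form of $\Lambda$ in $\E^\vee$, and that of the adjoint Higgs field on $\Lambda$. These are the two components of the Gauss--Manin derivative of the subspace $\overline L\subset H_\C$. Thus $\Theta\geq0$. Where its rank is maximal, its kernel is tangent to complex submanifolds along which $L$ is constant.

We claim that this rank is at least $\rho$. Otherwise, such a submanifold $U$ through a very general point has $\dim U>\max\{0,N-\nu\}$. Along $U$ we have $L\subset F^1$ and $\Lambda=(F^1+\overline L)/F^1$. For fixed $L$ and $\overline L$, these are algebraic conditions on the period torsor of $H$, of codimensions $rg-r(r-1)/2$ and $r(g-r)$. By Lemma \ref{l.AS} (with no marked points), $C$ is constant on $U$. This is impossible, because $\Theta$ is positive on the fibres of $\Gr_r\to\mathcal M_g$.

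The Hodge metric has logarithmic singularities, so it extends to a singular semipositive metric on $Q|_T$. The volume of a line bundle is at least the integral of the top power of the absolutely continuous part of a semipositive curvature current \cite{Bo}. Hence $(Q+\delta A)^N\gg\delta^{N-\rho}$ for small rational $\delta>0$.

Fix an integer $b>0$. Filter the sections of the multiples of $Q+\delta A$ by their order along $W$, and bound $-W$ by $A$ on each graded piece. This gives
\[ \operatorname{vol}(Q+\delta A-b\delta W)\geq(Q+\delta A)^N-Nb\delta\,(Q+(b+1)\delta A)^{N-1}\cdot W. \]
As $W$ is negligible, only the powers $Q^j$ with $j<\rho$ contribute to the last term, which is therefore $O_b(\delta^{N-\rho+1})$. So $Q+\delta A-b\delta W$ is big for some $\delta>0$. On a dense open set,
\[ h_W\leq b^{-1}h_A+(b\delta)^{-1}h_Q+O_b(1). \]
Finally, $Q$ is ample on the fibres of $\Gr_r\to\Mbar_g$, so $h_A\ll h(C)+\max\{1,h_Q\}$ on a dense open set, independently of $b$. Take $b$ large.
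\end{proof}

\section{Logarithmic plus exact differentials}\label{s.log}

We now construct the families to which Lemma \ref{l.negligible}(4) will be applied. Put $e_0=(4g)!$. For $0<q<g$, let $\mathcal Z_q$ be the stack over $\Z[1/e_0]$ of triples $(Y,\varphi,\alpha)$ such that:
\begin{itemize}
\item $Y$ is a smooth projective curve of genus $q$;
\item $\varphi$ is a non-constant rational function of degree less than $4g$, and $\alpha$ is a non-zero regular $1$-form;
\item $\varphi$ vanishes at every zero of $\alpha+d\varphi$.
\end{itemize}
It is of finite type, being locally closed in the Hodge bundle over a union of Hurwitz spaces. In characteristic $p$, a form is \emph{logarithmic} if it is $d\chi/\chi$ for a rational function $\chi$, or equivalently if it is fixed by the Cartier operator.

\begin{lemma}\label{l.dimension}
Let $p>4g$. At a point where $\alpha$ is proportional to a logarithmic form, $\mathcal Z_q\otimes\Fbar$ has dimension at most $q$.
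\end{lemma}

\begin{proof}
Scaling $(\varphi,\alpha)$, we may assume that $\alpha$ is logarithmic. This condition is locally given by $q$ equations. By Krull's theorem it suffices to show that it defines a finite set. So let $(Y,\varphi,d\chi/\chi)$ be a point over any algebraically closed field $k$ of characteristic $p$. We prove that it is defined over $\Fbar$.

The function $1+\alpha/d\varphi$ equals $1$ at the poles of $\varphi$ and vanishes only over $\varphi=0$. Its norm to $k(\varphi)$ is therefore
\[ \prod_j\frac{\varphi}{\varphi-b_j}, \]
where the $b_j$ are the critical values in $k^*$, with multiplicities.

Fix an absolute value on $k$ and give $k(\varphi)$ the Gauss norm of radius $\rho>1$. The derivation $d/d\varphi$ has operator norm at most $1/\rho$. The same holds for every extension of this norm to $k(Y)$, because an extension of degree less than $p$ is tame. Thus
\[ |\alpha/d\varphi|=|\chi^{-1}\,d\chi/d\varphi|<1, \]
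and the product above has absolute value $1$. This means that $|b_j|\leq\rho$ for all $j$.

Hence $|b_j|\leq1$ for every absolute value on $k$, so $b_j\in\Fbar$. A tame cover of the line with branch points in $\Fbar$ is defined over $\Fbar$. So are its regular logarithmic forms.
\end{proof}

Let $\mathcal Z_q^\circ\subset\mathcal Z_q$ be the open set where the fibres over $\Z[1/e_0]$ have dimension at most $q$. Scaling acts with finite stabilisers. So, in characteristic zero, the curves $Y$ occurring in $\mathcal Z_q^\circ$ depend on at most $q-1$ moduli.

We define $W_1\subset\Gr_1$, over $\Z[1/e_0]$, as the closure of the union of the loci (1), (3) and (4) of Lemma \ref{l.negligible}, using the families $\mathcal Z_q^\circ$ in (4). Its generic fibre is negligible.

\section{Stable reduction of torus covers}\label{s.reduction}

Let $R_0$ be the ring of Witt vectors of $\Fbar$ and let $R=R_0[\pi]$, where $\pi^e=p$. We normalise $\val(p)=1$ and assume that
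\[ p>e+4g. \]
Let $(\mathcal C,P_1,\dots,P_n)$ be a stable pointed curve over $R$ with smooth generic fibre. Let $E$ be an elliptic curve over $R$ with CM by an order of discriminant prime to $p$. The reduction of $E$ has a unique lift with this action. Therefore $E$ is defined over $R_0$, and it is the Serre--Tate canonical lift in the ordinary case. Let $\omega_E$ generate its invariant forms over $R_0$, and let $\log_E$ be the corresponding $p$-adic logarithm.

Let $f$ be a map of degree prime to $p$ from the generic fibre of $\mathcal C$ to that of $E$. Assume that $f(P_i)=0$ and that $\omega=f^*\omega_E$ has divisor $\sum k_iP_i$. Since $E$ contains no rational curves, $f$ extends to $\mathcal C$. Some component of the special fibre has degree prime to $p$ over $E$. Hence $\Lambda=f^*H^1(E,\mathcal O)$ is non-zero modulo $\pi$, and we get a point $y\in\Gr_1(R)$.

\begin{proposition}\label{p.reduction}
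If $\omega$ vanishes identically on a component of the special fibre, then the local equations of $W_1$ have valuation at least $1/e_0$ at $y$.
\end{proposition}

We keep this hypothesis for the rest of the section. It implies that the special fibre is reducible. The levels used below are the analogues of those in \cite{BCGGM}. That logarithmic and exact forms govern the bad reduction of covers is an idea from the work of Raynaud \cite{Ra} and Wewers \cite{We}.

\subsection{Levels and nodes}
For a component $Y$ of the special fibre, let $\mu(Y)\geq0$ be the valuation of $\omega$ along $Y$. Let $\omega_Y$ be the reduction of $\pi^{-e\mu(Y)}\omega$.

At a node of $Y$, write the completed local ring as $R[[z,z']]/(zz'-t)$, where $t$ is a power of $\pi$ and $z$ is a coordinate on $Y$. On the annulus $|t|<|z|<1$ the form $\omega$ has no zero, so
\[ \omega=\pi^{e\mu(Y)}z^a\,u\,\frac{dz}z, \]
with $a\in\Z$ and $u$ a unit of the local ring. Thus $u=\sum u_jz^j$ with $u_j\in R$, $u_0\in R^*$ and $\val(u_{-j})\geq j\val(t)$.

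The annulus maps into a residue disc of $E$. So $F=\log_E\circ f=\sum F_jz^j$ is an analytic primitive of $\omega$ on it, and
\[ jF_j=\pi^{e\mu(Y)}u_{j-a}. \]
Taking $j=0$ shows that $a\neq0$. The other branch $Y'$ has
\begin{equation}\label{e.levels} \mu(Y')=\mu(Y)+a\val(t). \end{equation}
In particular all components are smooth. We call the node \emph{descending} from $Y$ if $a>0$, and \emph{ascending} if $a<0$.

The form $\omega_Y$ has order $k_i$ at $P_i$, order $a-1$ at a node, and no other zero or pole. If $Y$ has genus $g_Y$ and $n_Y$ special points, stability gives
\begin{equation}\label{e.stable} \sum_{P_i\in Y}(k_i+1)+\sum_{\text{nodes of }Y}a=2g_Y-2+n_Y>0. \end{equation}
So $Y$ has a marked point or a descending node. Summing \eqref{e.stable} over the components with $\mu<\mu(Y)$, we see that the ascending nodes of $Y$ satisfy $\sum|a|\leq2g-2+n<4g$.

If $j<\min\{0,a\}$, then $(a-j)/e>\val(j)$, because $p>e+4g$. Hence
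\begin{equation}\label{e.polar} \val(F_j)\geq\mu(Y)\ \text{ for }j<0,\qquad\val(F_j)>\mu(Y)\ \text{ for }j<\min\{0,a\}. \end{equation}

Let $A_Y$ be the ring of functions on the affine formal open subscheme of $\mathcal C$ given by $Y$ minus its nodes. At each node it embeds isometrically in the ring $\mathcal L$ of series $\sum_{j\in\Z}c_jz^j$ with $c_j\in R$ and $c_j\to0$ as $j\to-\infty$.

\begin{lemma}\label{l.component}
Let $\Phi\in A_Y$ vanish at the marked points and have valuation $s\leq\mu(Y)$. Assume that its expansions $\sum\Phi_jz^j$ at the nodes satisfy:
\begin{enumerate}
\item for each $j<0$, either $\val(\Phi_j)>s$ or $\val(\Phi_j)\geq\val(F_j)$;
\item $\val(\Phi_0)>s$ at descending nodes.
\end{enumerate}
Then $s=\mu(Y)$. The reduction $\varphi$ of $\pi^{-es}\Phi$ is non-constant of degree less than $4g$, and $d\varphi$ is not a constant multiple of $\omega_Y$.
\end{lemma}

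\begin{proof}
By \eqref{e.polar}, the non-zero function $\varphi$ vanishes at the marked points and descending nodes, so it is not constant. Its only possible poles are the ascending nodes, with orders at most $|a|$, and it has none if $s<\mu(Y)$. This proves the first assertions.

As $\deg\varphi<p$, we have $d\varphi\neq0$. If $d\varphi$ were proportional to $\omega_Y$, then $\varphi$ would have order $k_i+1$ at $P_i$ and order $a$ at each descending node. By \eqref{e.stable} it would have more zeroes than poles.
\end{proof}

\subsection{The lowest component}
Since $e<p-1$, the logarithm identifies the points of $E$ which vanish modulo $\pi$ with the multiples of $\pi$, over any $p$-adically complete flat $R$-algebra.

\begin{lemma}\label{l.bottom}
The reduction of $y$ lies in $W_1$.
\end{lemma}

\begin{proof}
Choose $Y$ with $\mu=\mu(Y)$ maximal. It has no descending node. As $\mu>0$, the restriction $f_Y$ has zero differential.

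Suppose that $f_Y$ is constant. It is then zero, since $Y$ has a marked point. Lemma \ref{l.component} applies to $\Phi=\log_Ef$ and contradicts $d\Phi=\omega$.

So $f_Y$ is non-constant and inseparable, and $g_Y>0$. Another component maps separably to $E$, so $g_Y<g$. We may assume that the special fibre is of compact type, as otherwise we are in locus (1) of Lemma \ref{l.negligible}. If $E$ has supersingular reduction, Frobenius kills its $H^1(\mathcal O)$. Then $\Lambda$ restricts to zero on $Y$, and we are in locus (3).

Suppose that $E$ has ordinary reduction. Write $f_Y=\mathrm{Fr}^l\circ f'$ with $f'$ separable and $l\geq1$. The isogeny $\mathrm{Fr}^l$ lifts to an isogeny $\tau:E'\to E$ of canonical lifts, and $\tau^*\omega_E=p^l\omega_{E'}$ for a generator $\omega_{E'}$. Lift $f'$ to $\tilde f\in E'(A_Y)$ vanishing at the marked points, and put
\[ \Phi=\log_E(f-\tau\tilde f),\qquad\text{so that}\qquad d\Phi=\omega-p^l\tilde f^*\omega_{E'}. \]
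Let $s=\val(\Phi)$. If $s>l$, then $\omega_Y=f'^*\omega_{E'}$, which is absurd since $\omega_Y$ has poles. So $s\leq l$, and consequently $s\leq\mu$.

At a node, lift $f'$ to $f_z\in E'(R[[z]])$. Replacing $\tilde f$ by $f_z$ changes $\Phi$ by an element of $\pi p^l\mathcal L$. The result is $F-\log_E(\tau f_z)$, whose coefficients of negative index are the $F_j$. Thus Lemma \ref{l.component} applies. It gives $s=\mu$ and $d\varphi\neq\omega_Y$, which forces $\mu=l$. We obtain
\[ \omega_Y=f'^*\omega_{E'}+d\varphi. \]
The zeroes of $\omega_Y$ are the marked points, where $\varphi$ vanishes. The non-zero form $f'^*\omega_{E'}$ is proportional to a logarithmic form, because $E'$ is ordinary. By Lemma \ref{l.dimension}, $(Y,\varphi,f'^*\omega_{E'})$ lies in $\mathcal Z_{g_Y}^\circ$, and we are in locus (4).
\end{proof}

\subsection{Bounding the ramification}
Lemma \ref{l.bottom} only gives the bound $1/e$ in Proposition \ref{p.reduction}. To remove the dependence on $e$, we compare $f$ with its conjugates under $\sigma\in\operatorname{Gal}(R/R_0)$.

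Consider an affine formal \'etale chart of $\mathcal C$ with ring $A$ and coordinate $z$, or coordinates $zz'=t$ at a node. Let $\partial=z\,\partial/\partial z$ and $w=\omega(\partial)$. Let $\sigma_1,\sigma_2$ be $\sigma$-semilinear homomorphisms from $A$ to a $p$-adically complete flat $R$-algebra. Assume that they agree modulo $\pi$ and that $\sigma_2(z)=\sigma_1(z)\exp(b)$ with $b\equiv0$ modulo $\pi$. Regarding $f$ as a point of $E(A)$, Taylor's formula reads
\begin{equation}\label{e.Taylor} \log_E(\sigma_2f-\sigma_1f)=\sum_{j\geq1}\frac{b^j}{j!}\,\sigma_1(\partial^{j-1}w). \end{equation}
In particular, along a component $Y$, this has valuation greater than $\mu(Y)$.

Smooth pointed affine curves have unique formal lifts. So $\sigma$ extends to an automorphism $\sigma_Y$ of $A_Y$ which is trivial modulo $\pi$ and preserves the marked points. Put $\Phi_Y=\log_E(\sigma_Yf-f)$.

\begin{lemma}\label{l.integral}
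For all $\sigma$ and $Y$ we have $\val(\Phi_Y)>\mu(Y)$. Moreover $\mu(Y)\in\Z$.
\end{lemma}

\begin{proof}
At a node, compare $\sigma_Y$ with the action of $\sigma$ on the coefficients of $\mathcal L$. By \eqref{e.Taylor},
\[ \Phi_Y\equiv\sum_j(\sigma F_j-F_j)z^j\pmod{\pi^{e\mu(Y)+1}\mathcal L}. \]
The constant term $F_0$ is the same for the two branches of the node.

We use descending induction on $\mu(Y)$. The induction hypothesis gives $\val(\sigma F_0-F_0)>\mu(Y)$ at descending nodes. Write $\sigma\pi=\zeta\pi$. The reduction of $\pi^{-e\mu(Y)}d\Phi_Y=\pi^{-e\mu(Y)}(\sigma_Y\omega-\omega)$ is
\[ (\zeta^{e\mu(Y)}-1)\,\omega_Y. \]
If $\val(\Phi_Y)\leq\mu(Y)$, this contradicts Lemma \ref{l.component}. So $\val(\Phi_Y)>\mu(Y)$, and the displayed form is zero. As this holds for every $e$-th root of unity $\zeta$, we get $\mu(Y)\in\Z$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p.reduction}]
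By \eqref{e.levels} and Lemma \ref{l.integral}, $e_0\val(t)\in\Z$ at every node. Let $\sigma$ be an $e_0$-th power in $\operatorname{Gal}(R/R_0)$, so that it fixes every $t$. We use a version of Moser's trick to extend $\sigma$ to $\mathcal C$.

Cover the formal curve by small \'etale charts as above. At a marked point we take $z$ to be its equation, and at an unmarked smooth point we take $z$ to be a unit. In each chart, $w$ is a unit times a Laurent monomial in $\pi$ and $z$. For $b\in\pi A$, let $\sigma_b$ be the $\sigma$-semilinear automorphism of $A$, trivial modulo $\pi$, with $\sigma_b(z)=z\exp(b)$, and $\sigma_b(z')=z'\exp(-b)$ at a node. The ideal $wA$ is stable under $\partial$ and $\sigma_0$.

We claim that $\log_E(\sigma_0f-f)\in\pi wA$. Since $A$ is normal, this can be checked in codimension one. Along the components of the special fibre it follows from Lemma \ref{l.integral} and \eqref{e.Taylor}. Along $P_i$, all of $w$, $f$ and $\sigma_0f$ vanish to order $k_i+1$.

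By \eqref{e.Taylor}, after division by $\sigma_0(w)$, the equation $\sigma_bf=f$ becomes
\[ b+\sum_{j\geq2}c_j\frac{b^j}{j!}=b_0,\qquad c_j\in A,\quad b_0\in\pi A. \]
Since $e<p-1$, the sum is a contraction of $\pi A$, so there is a unique solution. On the unmarked smooth locus, every $\sigma$-semilinear automorphism which is trivial modulo $\pi$ is of the form $\sigma_b$. By uniqueness and density of this locus, the solutions glue.

We obtain a $\sigma$-semilinear automorphism of the formal pointed curve which is trivial on the special fibre and fixes $f$, hence $\Lambda$. So the homomorphism to $R$ from the universal deformation ring of the reduction of $(\mathcal C,P_1,\dots,P_n,\Lambda)$ is $\sigma$-invariant. The subring of $R$ fixed by all such $\sigma$ has ramification index dividing $e_0$. The equations of $W_1$ take their values in this subring, and in its maximal ideal by Lemma \ref{l.bottom}.
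\end{proof}

\section{Heights of arithmetic points}\label{s.height}

\begin{proposition}\label{p.height}
Let $S\subset\mathcal H(\kappa)$ be Hodge generic and defined over $\Qbar$. The arithmetic points of a dense Zariski open subset of $S$ satisfy $h(x)\ll D(x)\log(2D(x))$.
\end{proposition}

If not, there is a generic sequence of arithmetic points with $h(x)/(D\log2D)\to\infty$. Passing to a subsequence, we may assume that $r$ is constant and that the points $y=(C,\Lie B)$ are generic in a subvariety $T\subset\Gr_r$. This subvariety dominates the image of $S$ in $\mathcal M_g$, so Proposition \ref{p.proximity} applies to it. We shall prove that
\begin{equation}\label{e.goal} h(x)\ll(D+M^{1/4})\log M+h_W(y) \end{equation}
for a fixed negligible $W$.

Let us first see why this suffices. Give $\Lie B$ its N\'eron lattice and the metric induced by the polarisation of $J$. By results of Bost (see \cite[\S4]{Ga}), the Arakelov degree and the maximal slope of $(\Lie B)^\vee$ are at most $O(\max\{1,h_F(B)\}+\log\deg B)$. The restriction $\E_x\to(\Lie B)^\vee$ has norm at most one at every place, and it is non-zero on the tautological line $\eta=\C\omega$. A metric with logarithmic singularities computes the Weil height up to $O(\log M)$, by concavity of the logarithm. Hence Proposition \ref{p.factor} gives the upper bounds
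\begin{equation}\label{e.small} h_Q(y)\leq O(M^{1/4}),\qquad h_\eta(x)\leq O(M^{1/4}). \end{equation}
By Proposition \ref{p.proximity} with $\eps$ small, \eqref{e.goal} then becomes $h(x)\ll(D+M^{1/4})\log M$. As $M=2Dh(x)$, this gives first $h(x)\ll D^2$ and then $h(x)\ll D\log2D$, a contradiction.

To prove \eqref{e.goal}, let $\psi$ be the cotangent line at $P_1$ on $\Mbar_{g,n}$. It is nef, and it is big on every subvariety meeting $\mathcal M_{g,n}$ \cite[Thm.~0.4]{Ke}. So $h(x)\ll\max\{1,h_\psi(x)\}$ along our sequence, and it suffices to bound $h_\psi$. The leading coefficient of $\omega$ at $P_1$ defines an isomorphism
\begin{equation}\label{e.lead} \eta\longrightarrow\psi^{\otimes(k_1+1)} \end{equation}
over the stratum. Absolute values on $K$ extend the usual ones on $\Q$, and sums over places have weights $[K_v:\Q_v]/[K:\Q]$.

\subsection{The case $r\geq2$}
Let $W$ be the preimage of the boundary of $\Mbar_g$, which is negligible by Lemma \ref{l.negligible}. Compactify the stratum by the normalisation of its closure in the bundle of lines of $\E$ over $\Mbar_{g,n}$. The divisor of \eqref{e.lead} is supported over the boundary of $\Mbar_g$ and over the divisors $\Delta_I$, $|I|\geq2$, where the points $(P_i)_{i\in I}$ lie on a rational tail. In view of \eqref{e.small}, it suffices to show that
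\[ h_{\Delta_I}(x)\ll D+\log M. \]
Put $k=\sum_{i\in I}k_i$ and let $t$ be the smoothing parameter of the node defining $\Delta_I$.

Suppose that $x$ meets $\Delta_I$ at a place over $p$, of ramification index $e$. There is then a disc $|z|<1$ in $C$ whose marked points are the $(P_i)_{i\in I}$, all lying in $|z|\leq|t|$. This disc maps into a residue disc of $J$. So a primitive $F=\sum F_jz^j$ of $\omega$ on it is given by the logarithm of $J$. Since $\omega$ comes from $\theta$, which kills the $P_i-P_j$, we can take $F$ to vanish at all these marked points.

Thus $F$ has at least $k+2$ zeroes in $|z|\leq|t|$, and $|F_jt^j|\geq|F_{k+1}t^{k+1}|$ for some $j\geq k+2$. But $F'$ has exactly $k$ zeroes in $|z|<1$, so $F_{k+1}\neq0$ and $|jF_j|\leq|F_{k+1}|$. Hence $|t|^{j-k-1}\geq|j|$. This implies $-\log|t|\leq\log(k+2)$ and, since $\val(t)\geq1/e$, also $p\leq e+2g$. The finite places therefore contribute $O(D)$.

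At a complex place, work near a point over $\Delta_I$ of the compactification. There is a family of discs $|z|<1$ on which a generator of $\eta$ is
\[ u(z)\prod_{i\in I}(z-z_i)^{k_i}\,dz,\qquad z_i=O(t). \]
The divisor of $u$ is pulled back from the base, so $u(z)/u(0)$ extends as a unit by normality. By Hurwitz's theorem, in a small neighbourhood, the primitive of $\omega$ vanishing at one $z_i$ has only $k+1$ zeroes near $0$. So it does not vanish at all the $z_i$.

Thus some segment $[z_i,z_j]$ defines, by integration, a vector $\ell\in\Lie J$ with $\theta\ell\neq0$. The mean value inequality gives $\|\ell\|\ll|t|$. On the other hand, $\theta\ell$ is a period of $J$. By the matrix lemma, $|t|\geq M^{-O(1)}$. By compactness, the complex places contribute $O(\log M)$. This proves \eqref{e.goal} for $r\geq2$.

\subsection{The case $r=1$}
We need a $p$-adic bound due to Dwork, Robba and van der Poorten \cite{DR}, \cite{DP}. We recall its proof in the form that we use.

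\begin{lemma}\label{l.split}
A finite \'etale cover of degree $d$ of the open unit disc over $\C_p$ splits over the open disc of radius $1/(2d)$.
\end{lemma}

\begin{proof}
Apply Dwork's transfer theorem \cite[Ch.~9]{Ked} to the direct image of the trivial connection. It suffices to split the cover within distance $\rho/(2d)$ of a generic point of radius $\rho<1$, with $\rho\in|\C_p^*|$. Over the generic disc of radius $\rho$ the cover is a union of discs. After rescaling, it is given near each preimage of the centre by a series $\sum_{j\geq1}c_jz^j$ with $|c_{d'}|=1$ for some $d'\leq d$. The derivative has no zero, so $|jc_j|\leq|c_1|$ for all $j$. Hence $|c_1|\geq1/d$, and the series maps $|z|<1/2$ isomorphically onto the disc of radius $|c_1|/2$.
\end{proof}

Put $E=B$ and $f(P)=\theta(P-P_1)$. Then $f:C\to E$ sends $Z$ to $0$, and $\omega$ is proportional to $f^*\omega_E$. The degree $d$ of $f$ and the discriminant $\Delta$ of $\End E$ have size at most $M^{O(1)}$.

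Give $\psi$ the metric dual to the hyperbolic metric of $C\setminus\{P_2,\dots,P_n\}$, which has logarithmic singularities \cite{Wo}. At each place $v$, choose $\omega_E$ of norm one, and let $\lambda_v$ be minus the logarithm of the norm of the leading coefficient of $f^*\omega_E$ at $P_1$. The product formula gives
\begin{equation}\label{e.product} (k_1+1)h_\psi(x)=h_F(E)+\sum_v\lambda_v+O(\log M). \end{equation}

We claim that $\lambda_v\leq O(\log M)$ for all $v$. At a complex place, a flat disc of radius $\rho=M^{-O(1)}$ embeds around $0\in E$, by the matrix lemma. The map $f$ is branched only over $0$. So the component of the preimage containing $P_1$ is a disc $|z|<1$ with no other marked point, on which $f^*\omega_E=d(\rho z^{k_1+1})$. The Schwarz lemma gives $\|dz\|\gg1$ at $P_1$, and the claim follows.

At a finite place, let $\tau$ and $z$ be coordinates centred at $0\in E$ and at $P_1$ on their residue discs. Write $\tau\circ f=cz^{k_1+1}+\cdots$ and let $l$ be the least common multiple of the $k_i+1$. The normalised pull-back of $f$ by $\tau=s^l$ is \'etale over $|s|<1$. Lemma \ref{l.split} gives a map from $|s|<1/(2d)$ to $C$ which sends $0$ to $P_1$ and avoids the other marked points. Its image is a disc, so it lies in the residue disc of $P_1$ in the stable pointed model. Write it as $z=c's^{l/(k_1+1)}+\cdots$. Then $|c'|\leq(2d)^{l/(k_1+1)}$ and $cc'^{\,k_1+1}=1$. So $|c|\geq(2d)^{-l}$, which proves the claim.

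Now fix a large constant $c_0$. By the claim, the complex places and the places over the primes with $p\leq c_0D+M^{1/4}$ or $p\mid d\Delta$ contribute $O((D+M^{1/4})\log M)$ to \eqref{e.product}. At any other place, the completed maximal unramified extension of $K_v$ satisfies the assumptions of Section \ref{s.reduction}. If $\lambda_v>0$, then $f^*\omega_E$ vanishes on the component containing $P_1$. By Proposition \ref{p.reduction}, the local term of $h_{W_1}(y)$ is then at least $(\log p)/e_0$, whereas
\[ \lambda_v\ll\log M\leq4\log p. \]
So these places contribute $O(\max\{1,h_{W_1}(y)\})$. This proves \eqref{e.goal} with $W=W_1$, and completes the proof of Proposition \ref{p.height}.

\section{Counting Galois conjugates}\label{s.count}

Let $S$ be Hodge generic with Zariski dense arithmetic points. It is then defined over a number field $K_0$. We replace it by its smooth locus, and take $V$, $\Omega$ and $m$ as in Lemma \ref{l.AS}. Put
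\[ c_r=(g-r)+rg-\tfrac{r(r-1)}2+rm. \]

\begin{proposition}\label{p.count}
If the arithmetic points with $\dim B=r$ are Zariski dense in $S$, then $\dim S\geq c_r$.
\end{proposition}

Assume that $\dim S<c_r$. For an $r$-plane $L\subset V_\C$, transported flatly, we consider the condition
\begin{equation}\label{e.L} \omega\in L\subset F^1. \end{equation}
Let $\Xi_\delta$ be the set of $x\in S(\C)$ with the following property. There is an algebraic curve $\Gamma$ of degree at most $\delta$ in the Grassmannian of $V_{x,\C}$ such that $x$ is not isolated among the nearby points satisfying \eqref{e.L} for some $L\in\Gamma$. The proposition follows from the next two lemmas, which contradict each other. The constructibility argument in the first is as in \cite{BU}, and the counting in the second is as in \cite{HP}.

\begin{lemma}
No $\Xi_\delta$ is Zariski dense in $S$.
\end{lemma}

\begin{proof}
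Let $X_\Gamma\subset\Omega$ be the algebraic set where \eqref{e.L} holds for some $L\in\Gamma$. These sets form finitely many algebraic families. A point is non-isolated in the intersection of $X_\Gamma$ with its leaf if and only if the local ring of this intersection has length at least $j$ for every $j$. Each of these conditions is Zariski closed, because the jets of the leaves are algebraic. So $\Xi_\delta$ is constructible. If it is dense, it contains a very general point. Let $\Gamma$ be a corresponding curve.

For a fixed $L$, condition \eqref{e.L} is either empty or of codimension $c_r$ in each fibre of $\Omega$. Indeed, in $H_\C$ it takes $rg-r(r-1)/2$ conditions for a Lagrangian to contain an isotropic $r$-plane. It takes $g-r$ more for a line of that Lagrangian to lie in the plane. Finally, an element of $\Hom(H,V_0)_\C$ preserves \eqref{e.L} exactly when it vanishes on $L$, which is $rm$ conditions.

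Thus $\operatorname{codim}X_\Gamma\geq c_r-1\geq\dim S$. By Lemma \ref{l.AS}, we get a holomorphic germ $t\mapsto(x(t),L(t))\in S\times\Gamma$ satisfying \eqref{e.L}, with $x(t)$ non-constant but $C$ constant. So some zero $P_i(t)$ moves on $C$.

Let $\ell(t)\in\Lie J$ be the logarithm of
\[ \sum_jk_j(P_i-P_j)=(2g-2)P_i-K_C \]
obtained by integration along a flat relative cycle. The field $\C(L(t))$ has transcendence degree at most one. The absolute and relative periods of a suitable basis of $L(t)$ lie in this field, so $\ell(t)$ satisfies $r$ independent affine equations over it. If $r=1$, then $L(t)=\C\omega(t)$, and $P_i(t)$ is algebraic over this field. If $r\geq2$, then $P_i(t)$ adds at most one to the transcendence degree. In both cases,
\[ \operatorname{trdeg}_\C\C(P_i(t),\ell(t))\leq g. \]
But $C$ generates $J$, so this transcendence degree is $g+1$ by Ax's theorem \cite{Ax}.
\end{proof}

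\begin{lemma}
Some $\Xi_\delta$ is Zariski dense in $S$.
\end{lemma}

\begin{proof}
Take a generic sequence of arithmetic points with $\dim B=r$. By Proposition \ref{p.height} and Northcott's theorem, $D\to\infty$ and $M\ll D^3$.

Let $\mathcal F$ be the set of points of $S(\C)$ equipped with a reduced basis of $H_1(C,Z;\Z)$. By this we mean a symplectic basis with Siegel-reduced period matrix, completed by paths from $P_1$ to the other $P_i$ whose images in $\Lie J$ have real coordinates in $[0,1)$. The set $\mathcal F$, and the positions of $[\omega]$ and $F^1$ in these bases, are definable in $\mathbb R_{\rm an,exp}$ (see \cite{PS} and \cite[\S2]{BT}).

The point $x$ has $\gg D$ conjugates over $K_0$. Lift each of them to $\mathcal F$. The map $P\mapsto\theta(P-P_1)$ sends $(C,Z)$ to $(J,0)$, and the pull-back $L$ of $H^{1,0}(J)$ is an $r$-plane satisfying \eqref{e.L}. On the CM part of $H^1(J,\C)$, each eigenspace of $\theta'$ has pure Hodge type. So $L$ is the pull-back of a sum of eigenspaces of $\theta'$. By Proposition \ref{p.factor} and the matrix lemma, the integer matrices of $\theta'$ and of this pull-back have entries of size at most $M^{O(1)}$. Thus $L$ is an algebraic point of the Grassmannian, of bounded degree and of multiplicative height at most $D^{O(1)}$.

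Let $\mathcal Y$ be the definable set of pairs $(\tilde x,L)$, with $\tilde x\in\mathcal F$, which satisfy \eqref{e.L}. If one of our lifts is not isolated in the fibre of $\mathcal Y$ over its $L$, that conjugate lies in $\Xi_1$. Otherwise, all our pairs lie in the subset where $\tilde x$ is isolated in its fibre. This subset is a finite union of graphs of continuous definable maps $L\mapsto\tilde x(L)$.

We apply Pila's counting theorem \cite[Thm.~3.6]{Pi} to their domains. It says that the points of bounded degree and height at most $N$ of a definable set lie in $O_\eps(N^\eps)$ blocks contained in that set. A block is a connected open subset of a smooth semi-algebraic set. The blocks are cut out by hypersurfaces of bounded degree, so these semi-algebraic sets have complexity bounded independently of $N$.

For $\eps$ small and $D$ large, two distinct conjugates lie in the same graph over the same block. Join their planes inside the block by a chain of semi-algebraic arcs of bounded degree. Consider the last time at which $\tilde x(L)$ is the first conjugate. The arc leaving this point lies in a complex algebraic curve of bounded degree $\delta$, and it shows that this conjugate belongs to $\Xi_\delta$.

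So all but finitely many terms of the sequence have a conjugate over $K_0$ in $\Xi_\delta$. These conjugates again form a generic sequence.
\end{proof}

\section{Proofs of Theorems \ref{t.AO} and \ref{t.Galois}}\label{s.proofs}

Let $S$ be Hodge generic, and suppose that the arithmetic points with $\dim B=r$ are Zariski dense in it. Period charts are injective, so Lemma \ref{l.AS}(1) gives $\dim S\leq2g+m-1=c_1$. On the other hand,
\[ c_{j+1}-c_j=g-j-1+m\geq0\qquad(1\leq j<g). \]
By Proposition \ref{p.count}, we conclude that
\begin{equation}\label{e.final} \dim S=c_r=c_1=2g+m-1. \end{equation}

\begin{proof}[Proof of Theorem \ref{t.AO}]
The hypothesis above holds for some $r$, and $S$ is defined over $\Qbar$ because its algebraic points are dense. By \eqref{e.final}, $S$ is locally open in the projectivisation of the rational subspace of Lemma \ref{l.AS}(1). The cone over $S$ is therefore a $\mathrm{GL}_2^+(\mathbb R)$-invariant linear subvariety whose tangent space maps onto $H^1(C,\C)$. Mirzakhani and Wright \cite{MiW} proved that such a subvariety is a component of a stratum or a hyperelliptic locus in one.
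\end{proof}

\begin{proof}[Proof of Theorem \ref{t.Galois}]
By Noetherian induction, it suffices to prove the assertions on a dense open subset of each Hodge generic subvariety $S$ defined over $\Qbar$. As $g\geq3$, we have $c_2>c_1$, so \eqref{e.final} is impossible for $r\geq2$. Hence the arithmetic points of a dense open subset have $r=1$, and in particular degree one. After shrinking this subset, Proposition \ref{p.height} gives the height bound, and so $M\ll D^3$.

Such a point is a cover of an elliptic curve $E$, branched only over $0$, of degree at most $M^{O(1)}$. If it is square-tiled, then $E$ has CM by an order of $\Q(i)$ of conductor at most $M^{O(1)}$. There is an isogeny $E\to\C/\Z[i]$ whose degree is this conductor. The composition tiles $x$ with at most $M^{O(1)}\leq(2D)^c$ squares.
\end{proof}

\end{document}
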